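\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}

\newtheorem{Lem}{Lemma}
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Lem]{Remark}

\title[The Baum--Connes conjecture and cube complexes]{On the Baum--Connes conjecture for groups acting on cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Pimsner, Oyono-Oyono and Tu, a group acting on a tree inherits $K$-amenability and the Baum--Connes conjecture with coefficients from its stabilizers.
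We prove the same for actions on arbitrary CAT(0) cube complexes, without assuming finite dimension, local finiteness or properness.
It follows that $F/[R,R]$ satisfies the Baum--Connes conjecture with coefficients and the Kadison--Kaplansky conjecture for every normal subgroup $R$ of a countable free group $F$.
Earlier results on cube complexes need a metrically proper action.
We avoid this by working with a restricted tensor product of Toeplitz algebras.
\end{abstract}

\maketitle

\tableofcontents

\subsection*{Introduction}
In \cite{Pim} Pimsner computes the $K$-theory of crossed products by a group acting on a tree in terms of the stabilizers of vertices and edges.
Extending a theorem of Julg and Valette (see \cite{JV}), he deduces that the group is $K$-amenable if its stabilizers are.
Oyono-Oyono and Tu obtained the corresponding statement for the Baum--Connes conjecture with coefficients (see \cite{OO} and \cite{Tu1}).
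In these results the tree need not be locally finite and the action need not be proper.

CAT(0) cube complexes are the higher-dimensional counterparts of trees, and one would like to have the same theorems for them.
If the action is metrically proper, the group has the Haagerup property and the theorem of Higson and Kasparov applies (see \cite{HK}).
For proper actions on complexes of bounded geometry there is a combinatorial approach, due to Brodzki, Guentner and Higson for $K$-amenability and to the same authors with Nishikawa for the Baum--Connes conjecture in the cocompact case (see \cite{BGH} and \cite{BGHN}).
These theorems do not cover all free actions.
If the complex is not locally finite, infinitely many group elements may move a vertex by a bounded amount, and the group may fail to have the Haagerup property.

In this note we remove all hypotheses on the complex and on the action.
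Let a countable group $G$ act on a CAT(0) cube complex.
We show that the equivariant Kasparov category of $G$ is generated by algebras induced from the stabilizers of cubes.
Consequently, each of the following properties passes from the stabilizers of cubes to $G$: the Baum--Connes conjecture with coefficients, the strong Baum--Connes conjecture, $K$-amenability, and the existence of a $\gamma$-element (see Theorem \ref{main}).
The last of these gives the Novikov conjecture for countable subgroups of the complex plane Cremona group.

Our main application concerns the torsion-free groups $F/[R,R]$, where $R$ is a normal subgroup of a countable free group $F$.
The extension theorems of \cite{CE} give the Baum--Connes conjecture for such a group provided that $F/R$ satisfies the conjecture with coefficients.
We prove it for every $R$.
In particular, $C^{\ast}_r(F/[R,R])$ never contains a non-trivial idempotent (see Theorem \ref{free}).
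Thus every countable group, including the counterexamples of Higson, Lafforgue and Skandalis (see \cite{HLS}), is the quotient by a free abelian normal subgroup of a group satisfying the conjecture with coefficients.

The proof follows Kasparov's Dirac--dual Dirac method.
As in the work of Kasparov and Skandalis (see \cite{KS}) we attach a non-commutative algebra to the complex.
Ours is a restricted tensor product with one Toeplitz-type factor for each half-space.
The Bott class is a Koszul complex in the manner of \cite{JV} and \cite{BGH}, and the use of weights tending to infinity is borrowed from \cite{HK} and \cite{BGH}.\footnote{Decompositions of an infinite tensor product according to finite sets of factors also underlie the computation of the $K$-theory of Bernoulli shifts in \cite{CEKN}, where the Baum--Connes conjecture is an input.}
The product of the Bott and Dirac classes is computed by a homotopy that involves only finitely many factors for each group element.

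\subsection*{Setup}
We fix a countable group $G$ and a countable $G$-set $W$.
The group acts on functions on $W$ by $(gf)(x)=f(g^{-1}x)$.
We also fix a function $m\colon W\to\{0,1\}$ such that, for every $g\in G$, the functions $gm$ and $m$ differ at only finitely many points.
In other words, $m$ is the characteristic function of a commensurated subset.

Let $V$ be the $G$-set of all functions $W\to\{0,1\}$ that agree with $m$ outside a finite set.
A subgroup of $G$ is \emph{elliptic} if it fixes an element of $V$.
A \emph{$k$-cube} of $V$ is a pair $(S,v)$, where $S\subseteq W$ has $k$ elements and $v$ is the restriction of an element of $V$ to $W\smallsetminus S$.
The stabilizer of $(S,v)$ is elliptic, since it fixes the extension of $v$ by zero.
The letters $S$, $T$ and $Y$ always denote finite subsets of $W$.

All tensor products of $C^{\ast}$-algebras are minimal.
We write $\KK^G$ for the Kasparov category of separable $G$-$C^{\ast}$-algebras.
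It is triangulated and has countable direct sums.
A full triangulated subcategory is \emph{localizing} if it is closed under countable direct sums; it is then closed under retracts.
We use the following facts from \cite{MN}, Sections 2 and 3.
\begin{enumerate}[(K1)]
\item An extension with an equivariant completely positive contractive section gives an exact triangle.
\item Let $A$ be the closure of an increasing union of $G$-stable subalgebras $A_k$.
Suppose there are equivariant completely positive contractions $A\to A_k$ converging pointwise to the identity.
Then $A$ is the homotopy colimit of the $A_k$.
In particular, it lies in every localizing subcategory containing all $A_k$.
\item Restriction, induction, tensoring with a fixed algebra and both crossed products are exact functors that preserve countable direct sums.
For a subgroup $L\subseteq G$, an $L$-algebra $D$ and a $G$-algebra $D'$ one has
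$$(\Ind_L^G D)\otimes D'\cong\Ind_L^G(D\otimes D'),\qquad \KK^G_\ast(\Ind_L^G D,D')\cong\KK^L_\ast(D,D').$$
\end{enumerate}
Let $\cL\subseteq\KK^G$ be the localizing subcategory generated by all algebras induced from elliptic subgroups.

\section{The algebra of a commensurated subset}

\subsection{Restricted tensor products}
Let $U$ be the shift $\delta_k\mapsto\delta_{k+1}$ on $\ell^2(\Z)$.
Let $p_0$ and $p_1$ be the projections onto $\C\delta_0$ and $\C\delta_1$.
We put
$$q=1-p_0,\qquad t_0=q,\qquad t_1=qU^{\ast}.$$
For $i\in\{0,1\}$ we have
\begin{equation}\label{relations}
qt_i=t_i,\qquad t_it_i^{\ast}=q,\qquad t_i^{\ast}t_i=1-p_i.
\end{equation}
Both $t_0$ and $t_1$ preserve the decomposition $\ell^2(\Z)=\ell^2(\Z_{\leq0})\oplus\ell^2(\Z_{\geq1})$.
Let $B$ be the unital $C^{\ast}$-algebra generated by $t_1$ and
$$J=\cK(\ell^2(\Z_{\leq0}))\oplus\cK(\ell^2(\Z_{\geq1})).$$
Then $J$ is an ideal of $B$ containing $p_0$ and $p_1$.
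The quotient $\bar B=B/J$ is generated by a unitary, hence commutative.

The Fourier transform identifies $U$ with multiplication by $e^{i\theta}$ on $L^2[0,2\pi]$.
Let $h$ be the operator corresponding to multiplication by $\theta$, so that $U=e^{ih}$.
We put
$$B^{+}=C^{\ast}(1,h)+\cK(\ell^2(\Z))\supseteq B.$$
The algebra $C^{\ast}(1,h)$ contains no non-zero compact operator.
So there is a unital $\ast$-homomorphism $\sigma\colon B^{+}\to B^{+}$ that fixes $h$ and kills the compact operators.
The algebras $B$ and $B^{+}$ are nuclear.

Let $\cZ$ be the $G$-set of all functions $n\colon W\to\Z$ that agree with $m$ outside a finite set, and put $\cH=\ell^2(\cZ)$.
Given an operator $b$ on $\ell^2(\Z)$ and $x\in W$, we write $b^{(x)}$ for the operator on $\cH$ that acts by $b$ in the coordinate $x$.
For $v\in V$ let $e_S^v$ be the projection onto the closed span of those $\delta_n$ with $n=v$ outside $S$.
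We abbreviate $e_S=e_S^m$.
The range of $e_S$ is $\ell^2(\Z)^{\otimes S}$.

Let $A(S)$ be the algebra $B^{\otimes S}$, acting in the obvious way on the range of $e_S$ and by zero on its orthogonal complement.
For $S\subseteq T$ we have $A(S)\subseteq A(T)$, the inclusion being $b\mapsto b\otimes\bigotimes_{x\in T\smallsetminus S}p_{m(x)}$.
We define
$$A=\overline{\bigcup_S A(S)}.$$
This is a restricted tensor product with respect to projections (cf.~\cite{Bl}).
Replacing $B$ by $B^{+}$ we obtain algebras $A^{+}(S)$ and $A^{+}$.

If $v=m$ outside $S$, then $e_S^v=e_S$.
Hence $A$ and $A^{+}$ do not change if $m$ is replaced by another element of $V$.
In particular, both contain all $e_S^v$ and are stable under conjugation by $G$.
The inclusion $j\colon A\to A^{+}$ is equivariant, and the $e_S$ form an approximate unit of both algebras.
For $b\in B$ (respectively $b\in B^{+}$) the operator $b^{(x)}$ is a multiplier of $A$ (respectively $A^{+}$).

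\subsection{The filtration by cubes}
Let $I_S$ be the closure of the union of the algebras
$$B^{\otimes S}\otimes J^{\otimes(T\smallsetminus S)}\subseteq A(T),\qquad T\supseteq S.$$
The union is increasing because $p_0,p_1\in J$.
Each $I_S$ is an ideal of $A$, and we have $gI_Sg^{-1}=I_{gS}$ and $I_SI_T\subseteq I_{S\cap T}$.
Let $A_k$ be the closed span of the $I_S$ with $|S|\leq k$, and put $A_{-1}=0$.
The $A_k$ are $G$-stable ideals with dense union.

Let $\cZ_S$ be the set of restrictions of elements of $\cZ$ to $W\smallsetminus S$.
For a cube $(S,v)$ let $\cZ_{S,v}$ be the set of those $n\in\cZ_S$ for which $n(x)\geq1$ holds exactly when $v(x)=1$.
With respect to the factorization $\cH=\ell^2(\Z)^{\otimes S}\otimes\ell^2(\cZ_S)$ we have
\begin{equation}\label{ideal}
I_S=B^{\otimes S}\otimes J_S,\qquad\text{where}\quad J_S=\bigoplus_{v}\cK(\ell^2(\cZ_{S,v})).
\end{equation}

\begin{Lem}\label{graded}
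For every $k\geq0$ there is a $G$-equivariant isomorphism
$$A_k/A_{k-1}\cong\bigoplus_{|S|=k}\bar B^{\otimes S}\otimes J_S.$$
This algebra belongs to $\cL$.
\end{Lem}
\begin{proof}
The images in $A_k/A_{k-1}$ of the ideals $I_S$ with $|S|=k$ are pairwise orthogonal and span a dense subspace.
Hence the quotient is their direct sum.
The intersection of two closed ideals is their product, so $I_S\cap A_{k-1}$ is the sum of the ideals $I_T$ with $T\subsetneq S$.
By \eqref{ideal} and nuclearity the quotient of $I_S$ by this sum is $\bar B^{\otimes S}\otimes J_S$.

The right hand side is the direct sum of the algebras $\bar B^{\otimes S}\otimes\cK(\ell^2(\cZ_{S,v}))$ over all $k$-cubes, and $G$ permutes the summands as it permutes the cubes.
The sum over one orbit is induced from the stabilizer of a cube, which is elliptic.
\end{proof}

\begin{Pro}\label{cellular}
The algebra $A$ belongs to $\cL$.
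\end{Pro}
\begin{proof}
Lemma \ref{graded}, (K1) and the first part of the following lemma show by induction that every $A_k$ belongs to $\cL$.
The second part of the lemma allows us to apply (K2).
\end{proof}

\begin{Lem}\label{sections}
\begin{enumerate}[(i)]
\item The quotient map $A_k\to A_k/A_{k-1}$ has an equivariant completely positive contractive section.
\item There are equivariant completely positive contractions $A\to A_k$ that converge pointwise to the identity.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\rho\colon\Z\to\Z_{\geq0}$ be the distance to the set $\{0,1\}$.
For an integer $r$ let $f_r\in J$ be the projection onto the span of those $\delta_l$ with $\rho(l)\leq r$.

For the first claim we may assume that $k\geq1$.
For $|S|=k$ let $\chi_S$ be the projection of $\cH$ onto the closed span of those $\delta_n$ with
$$\rho(n(x))>\rho(n(y))\qquad\text{for all } x\in S \text{ and } y\notin S.$$
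These projections are pairwise orthogonal and satisfy $g\chi_Sg^{-1}=\chi_{gS}$.

The ideal $I_S$ is the closed span of elements $a=b\otimes u$, where $b\in B^{\otimes S}$ and $u\in J_S$ is a matrix unit.
Let $\C\delta_n$, $n\in\cZ_S$, be the range of $u$, and let $r$ be the maximum of $\rho\circ n$ (put $r=-1$ if $S=W$).
Then
$$\chi_Sa=\bigl((1-f_r)^{\otimes S}\,b\bigr)\otimes u.$$
This element lies in $I_S$ and is congruent to $a$ modulo $A_{k-1}$.
By continuity and by taking adjoints, $\chi_Sa\chi_S$ lies in $I_S$ and is congruent to $a$ for every $a\in I_S$.

Since $\bar B$ is commutative, there is a unital completely positive section $s\colon\bar B\to B$.
The map
$$\bigoplus_{|S|=k}\bar B^{\otimes S}\otimes J_S\longrightarrow A_k,\qquad (a_S)_S\longmapsto\sum_S\chi_S\,(s^{\otimes S}\otimes\id)(a_S)\,\chi_S$$
is well-defined, completely positive and contractive, because the $\chi_S$ are pairwise orthogonal.
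It is equivariant, and by the above it is a section.

For the second claim let $E_k$ be the projection onto the closed span of those $\delta_n$ for which $\rho(n(x))>0$ holds for at most $k$ points $x$.
It commutes with $G$.
For an elementary tensor $a=\bigotimes_{x\in S}b_x\in A(S)$ we have
$$E_ka=\sum_{T\subseteq S,\ |T|\leq k}\ \bigotimes_{x\in T}(1-f_0)b_x\otimes\bigotimes_{x\in S\smallsetminus T}f_0b_x.$$
The summand indexed by $T$ lies in $I_T$.
Thus $E_kA\subseteq A_k$ and, taking adjoints, $AE_k\subseteq A_k$.
The maps $a\mapsto E_kaE_k$ restrict to the identity on $A(S)$ as soon as $k\geq|S|$, so they have the required properties.
\end{proof}

\section{The Baum--Connes conjecture}

\subsection{Dirac and Bott classes}
Let $\Lambda$ be the Hilbert space completion of the exterior algebra of $\ell^2(W)$, graded by parity and equipped with its natural action of $G$.
It is the orthogonal sum of the lines $\Lambda_S$ spanned by $\bigwedge_{x\in S}\delta_x$.
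We write $\varepsilon_x$ for exterior multiplication by $\delta_x$.

We begin with the Dirac class.
For $T\supseteq S$ consider the endomorphism of $A^{+}(T)$ that applies $\sigma$ to the factors indexed by $S$.
These endomorphisms are compatible as $T$ grows, so they define a representation $\pi_S$ of $A^{+}$ on $\cH$.
Let $\pi$ be the representation of $A^{+}$ on $\Lambda\otimes\cH$ that is given by $\pi_S$ on $\Lambda_S\otimes\cH$.
It is even and $G$-equivariant.
Since $\sigma(1)=1$ and $\sigma(p_0)=\sigma(p_1)=0$, the operator $\pi(e_T)$ is the projection onto
\begin{equation}\label{range}
\cH_T=\bigoplus_{S\subseteq T}\Lambda_S\otimes e_T\cH.
\end{equation}

We view functions on $\Z$ as diagonal operators on $\ell^2(\Z)$.
The convex hull of an approximate unit of an ideal contains a quasicentral one (see \cite{Arv}, Theorem 1).
So for each $k\geq1$ there is a convex combination $a_k$ of characteristic functions of intervals $[-l,l]$, $l\geq k$, with $\|[a_k,h]\|\leq2^{-k}$.
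The function $\nu=\sum_{k\geq1}(1-a_k)$ is finite everywhere, vanishes at $0$ and $1$, and tends to infinity.
Moreover, $h$ preserves the domain of $\nu$ and $[\nu,h]$ is bounded.
Let $\partial$ be the odd self-adjoint operator on $\Lambda\otimes\cH$ that acts on $\Lambda\otimes\delta_n$ by the finite sum
$$\sum_{x\in W}\nu(n(x))\,(\varepsilon_x+\varepsilon_x^{\ast}).$$

\begin{Lem}\label{dirac}
The triple $(\Lambda\otimes\cH,\pi,\partial(1+\partial^2)^{-1/2})$ defines a class $\alpha\in\KK^G(A^{+},\C)$.
\end{Lem}
\begin{proof}
The operator $\partial$ commutes with $G$.
It is enough to check the remaining axioms on the subalgebras $A^{+}(T)$.
Such a subalgebra acts by zero on the orthogonal complement of $\cH_T$.
The subspace $\cH_T$ reduces $\partial$, because $\nu(m(x))=0$ for all $x$.
On $\cH_T$ we have $\partial^2=\sum_{x\in T}\nu(n(x))^2$, so the restriction of $\partial$ has compact resolvent.

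The unital algebra $A^{+}(T)$ is generated by the elements $b^{(x)}e_T$, where $x\in T$ and $b$ is either $h$ or a matrix unit.
On $\cH_T$ such an element acts as
$$\varepsilon_x^{\ast}\varepsilon_x\otimes b^{(x)}+\varepsilon_x\varepsilon_x^{\ast}\otimes\sigma(b)^{(x)}.$$
This operator preserves the domain of $\partial$ and commutes with the summands of $\partial$ indexed by $y\neq x$.
Its commutator with the summand indexed by $x$ is bounded.
Indeed, for $b=h$ this follows from the boundedness of $[\nu,h]$, and for a matrix unit $b$ the operators $\nu b$ and $b\nu$ are bounded and $\sigma(b)=0$.
The claim now follows from the theorem of Baaj and Julg that the bounded transform of an unbounded Kasparov module is a Kasparov module (see \cite{BJ}).
\end{proof}

We turn to the Bott class.
Put $q_S=\prod_{x\in S}q^{(x)}$ and consider the graded Hilbert $A$-module
$$\cE=\bigoplus_S\Lambda_S\otimes q_SA$$
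with the diagonal action of $G$.
For $x\in W$ and $i\in\{0,1\}$ the formula
$$D_{x,i}=\varepsilon_x\otimes t_i^{(x)}+\varepsilon_x^{\ast}\otimes(t_i^{\ast})^{(x)}$$
defines an odd self-adjoint operator on $\cE$.
Operators attached to different points of $W$ anticommute, and $gD_{x,i}g^{-1}=D_{gx,i}$.
By \eqref{relations} the square of $D_{x,i}$ is the projection
$$N_{x,i}=1-\varepsilon_x^{\ast}\varepsilon_x\otimes p_i^{(x)}.$$

Fix $v\in V$.
Let $Q_T^v$ be the projection onto $\bigoplus_{S\subseteq T}\Lambda_S\otimes q_Se_T^vA$, which is the common kernel of the $N_{x,v(x)}$ with $x\notin T$.
It is a compact operator on $\cE$, because $e_T^v\in A$.
As $T$ grows, the $Q_T^v$ converge strongly to the identity.
Hence the compact projections
$$P_T^v=Q_T^v\prod_{x\in T}N_{x,v(x)}$$
are pairwise orthogonal and $\cE=\bigoplus_TP_T^v\cE$.
They commute with every $D_{x,v(x)}$.

For a finitely supported function $\lambda\colon W\to\R$ we put $c_v(\lambda)=\sum_x\lambda(x)D_{x,v(x)}$.
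Then
\begin{equation}\label{clifford}
c_v(\lambda)c_v(\mu)+c_v(\mu)c_v(\lambda)=2\sum_x\lambda(x)\mu(x)N_{x,v(x)}.
\end{equation}
In particular, $\|c_v(\lambda)\|$ is at most the $\ell^2$-norm $\|\lambda\|$.
Given a function $w\colon W\to[0,\infty)$, let $w_T$ be its product with the characteristic function of $T$.
We define the odd self-adjoint contraction
$$\Phi(v,w)=\bigoplus_Tc_v\bigl(w_T/\|w_T\|\bigr)P_T^v,$$
where a summand with $w_T=0$ is understood to be zero.
If $w$ has no zeros, then $\Phi(v,w)^2=1-P_\emptyset^v$.
We call $w$ \emph{proper} if all its sublevel sets are finite.

\begin{Lem}\label{compact}
Let $v\in V$ and $w,w'\colon W\to[0,\infty)$.
\begin{enumerate}[(i)]
\item\label{C1} If $w$ is proper and $w-w'$ is bounded, then $\Phi(v,w)-\Phi(v,w')$ is compact.
\item\label{C2} If $w$ vanishes on $Y$, then
\begin{equation}\label{blocks}
\Phi(v,w)=\bigoplus_{T\cap Y=\emptyset}c_v\bigl(w_T/\|w_T\|\bigr)\,Q^v_{T\cup Y}\prod_{x\in T}N_{x,v(x)}.
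\end{equation}
In particular, $\Phi(v,w)$ does not depend on the values of $v$ on $Y$.
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose that $|w-w'|\leq C$.
For all but finitely many $T$ we have $w_T\neq0$.
For these $T$ the norm of $\Phi(v,w)-\Phi(v,w')$ on $P_T^v\cE$ is at most
$$\frac{2\|w_T-w'_T\|}{\|w_T\|}\leq\frac{2C|T|^{1/2}}{\|w_T\|}.$$
The $P_T^v$ are compact, so it is enough to show that for each $K>0$ only finitely many $T$ satisfy $\|w_T\|^2\leq K|T|$.
Let $l$ be the number of points at which $w^2\leq2K$.
At least half of the points of such a $T$ are among these, so $|T|\leq2l$.
Hence $T$ is contained in the finite set on which $w^2\leq2lK$.
This proves the first claim.

For the second claim note that $w_{T\cup Y'}=w_T$ for $Y'\subseteq Y$ and that
$$\sum_{Y'\subseteq Y}P^v_{T\cup Y'}=Q^v_{T\cup Y}\prod_{x\in T}N_{x,v(x)}$$
whenever $T$ and $Y$ are disjoint.
\end{proof}

Choose a proper length function $\ell$ on $G$ and representatives $x_1,x_2,\ldots$ of the $G$-orbits in $W$.
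For $x\in Gx_k$ we put
$$w(x)=k+\min\{\ell(g)\mid gx_k=x\}.$$
The function $w$ is proper and positive, and $gw-w$ is bounded for every $g\in G$.
We put $\Phi=\Phi(m,w)$.
Then $1-\Phi^2=P_\emptyset^m$ is compact.

Given $g\in G$, let $Y$ be the set on which $gm$ and $m$ differ.
Let $w'$ agree with $w$ outside $Y$ and vanish on $Y$.
By Lemma \ref{compact} we have, modulo compact operators,
$$g\Phi g^{-1}=\Phi(gm,gw)\equiv\Phi(gm,w')=\Phi(m,w')\equiv\Phi.$$
Thus $(\cE,\Phi)$ defines a class $\beta\in\KK^G(\C,A)$.

\begin{Pro}\label{retract}
The composite
$$\C\xrightarrow{\ \beta\ }A\xrightarrow{\ j\ }A^{+}\xrightarrow{\ \alpha\ }\C$$
is the identity in $\KK^G$.
\end{Pro}
\begin{proof}
For $g\in G$ put
$$U_g=\prod_{x\in W}\bigl(U^{(x)}\bigr)^{m(x)-gm(x)}.$$
The product is finite, and $U_g\delta_{gm}=\delta_m$.
By Lemma \ref{homotopy} below, $j\circ\beta$ is represented by the even module $e_\emptyset A^{+}$, with the zero operator and the action $\kappa(g)a=U_g\,gag^{-1}$.
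The Kasparov product with $\alpha$ is therefore represented by a cycle on
$$e_\emptyset A^{+}\otimes_\pi(\Lambda\otimes\cH)\cong\pi(e_\emptyset)(\Lambda\otimes\cH).$$
By \eqref{range} this is the even line spanned by $1\otimes\delta_m$.
It remains to compute the action of $G$ on this line.
The element $\kappa(g)e_\emptyset=U_ge_\emptyset^{gm}$ is the matrix unit sending $\delta_{gm}$ to $\delta_m$.
So $g$ maps $1\otimes\delta_m$ to
$$\pi(\kappa(g)e_\emptyset)(1\otimes\delta_{gm})=1\otimes\delta_m.$$
Hence the product is the class of the trivial representation.
\end{proof}

\begin{Lem}\label{homotopy}
The class $j\circ\beta\in\KK^G(\C,A^{+})$ is represented by the module $e_\emptyset A^{+}$ with the action $\kappa$ and the zero operator.
\end{Lem}
\begin{proof}
Since $A$ contains an approximate unit of $A^{+}$, the class $j\circ\beta$ is represented by $\cE^{+}=\bigoplus_S\Lambda_S\otimes q_SA^{+}$ with the operator $\Phi$, defined by the same formulas as before.

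We first deform the action of $G$.
For $s\in[0,1]$ and $x\in W$ let $\theta_{x,s}$ be the even unitary on $\cE^{+}$ that acts on $\Lambda_S\otimes q_SA^{+}$ by $(e^{ish})^{(x)}$ if $x\notin S$ and by the identity if $x\in S$.
These unitaries commute with each other, and $g\theta_{x,s}g^{-1}=\theta_{gx,s}$.
The map $g\mapsto m-gm$ is a cocycle with values in the finitely supported integer-valued functions on $W$.
Therefore
$$\kappa_s(g)=\Bigl(\prod_{x\in W}\theta_{x,s}^{\,m(x)-gm(x)}\Bigr)\circ g$$
is an action of $G$ on the Hilbert module $\cE^{+}$, and $\kappa_0$ is the original action.

The unitary $\theta_{y,s}$ commutes with $D_{x,i}$ for $x\neq y$ and with $Q_T^m$ for $y\in T$.
By \eqref{blocks} it commutes with $\Phi(m,w')$ whenever $w'(y)=0$.
Lemma \ref{compact} \eqref{C1} then shows that $[\theta_{y,s},\Phi]$ is compact.
Thus $(\cE^{+},\kappa_s,\Phi)$ is an equivariant cycle for every $s$.
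For fixed $g$ the finite product above is norm continuous in $s$.
So these cycles form a homotopy.

Since $t_1=t_0U^{\ast}$, we have $\theta_{x,1}D_{x,0}\theta_{x,1}^{\ast}=D_{x,1}$.
It follows that
$$\kappa_1(g)\,D_{x,m(x)}\,\kappa_1(g)^{-1}=D_{gx,m(gx)}$$
for all $g$ and $x$.
The range of $P_T^m$ is a joint eigenspace of the squares of the operators $D_{x,m(x)}$.
Hence $\kappa_1(g)$ conjugates $P_T^m$ to $P_{gT}^m$.
Consequently $P_\emptyset^m$ and the operator $\Psi=\Phi(m,1)$, formed with the constant weight $1$, commute with $\kappa_1$.

We now deform the operator, by the usual positivity argument (cf.~\cite{Sk}).
By \eqref{clifford} the operator $\Phi\Psi+\Psi\Phi$ acts on each $P_T^m\cE^{+}$ by a non-negative scalar.
So
$$\Phi_t=(\Phi\cos t+\Psi\sin t)\bigl(1+(\Phi\Psi+\Psi\Phi)\sin t\cos t\bigr)^{-1/2},\qquad 0\leq t\leq\pi/2,$$
is a norm continuous path of odd self-adjoint operators with $\Phi_t^2=1-P_\emptyset^m$.
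Each $\Phi_t$ lies in the unital $C^{\ast}$-algebra generated by $\Phi$ and $\Psi$, and is therefore $\kappa_1$-invariant modulo compact operators.

Thus $j\circ\beta$ is represented by $(\cE^{+},\kappa_1,\Psi)$.
This cycle is the sum of a degenerate cycle and the module $P_\emptyset^m\cE^{+}=e_\emptyset A^{+}$ with the zero operator.
On the latter $\kappa_1$ agrees with $\kappa$.
\end{proof}

\begin{Cor}\label{generate}
We have $\cL=\KK^G$.
\end{Cor}
\begin{proof}
By Propositions \ref{cellular} and \ref{retract} the algebra $\C$ is a retract of an object of $\cL$.
Hence it belongs to $\cL$.
By (K3) the category $\cL$ is stable under tensoring with any $G$-algebra.
\end{proof}

\subsection{Groups acting on cube complexes}
We recall the properties in question, following \cite{MN}.
The group $G$ satisfies the \emph{Baum--Connes conjecture with coefficients} if the assembly map
$$K_\ast^{\mathrm{top}}(G,D)\longrightarrow K_\ast(D\rtimes_rG)$$
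is bijective for every separable $G$-algebra $D$.
It is \emph{$K$-amenable} if $D\rtimes G\to D\rtimes_rG$ is a $\KK$-equivalence for every such $D$ (see \cite{Cu}).

Let $\mathcal{P}_G\subseteq\KK^G$ be the localizing subcategory generated by the algebras induced from finite subgroups.
Let $\mathcal{N}_G$ consist of the algebras that are zero in $\KK^L$ for every finite subgroup $L$.
Both classes are preserved by restriction to subgroups and by tensor products with arbitrary algebras.
There is an exact triangle $\mathsf{P}\to\C\to\mathsf{N}$ with $\mathsf{P}\in\mathcal{P}_G$ and $\mathsf{N}\in\mathcal{N}_G$.

The \emph{strong Baum--Connes conjecture} asserts that $\mathcal{P}_G=\KK^G$.
It implies both of the previous properties.
By \cite{HK} it holds for groups with the Haagerup property, in particular for amenable groups.
Finally, $G$ \emph{has a $\gamma$-element} if $\mathsf{P}\to\C$ has a left inverse.
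By \cite{MN}, Theorem 8.3, this is equivalent to $\KK^G_\ast(\mathsf{N},\mathsf{P})=0$, and also to the vanishing of $\KK^G_\ast(D,D')$ for all $D\in\mathcal{N}_G$ and $D'\in\mathcal{P}_G$.
In that case all assembly maps for $G$ are split injective, and $G$ satisfies the Novikov conjecture.

In the following theorem the complex may have cubes of arbitrarily large dimension and need not be locally finite.

\begin{Thm}\label{main}
Let $G$ be a countable group acting by cubical automorphisms on a CAT(0) cube complex $X$.
\begin{enumerate}[(i)]
\item\label{M1} The algebras induced from stabilizers of cubes of $X$ generate $\KK^G$ as a localizing subcategory.
\item\label{M2} If the stabilizer of every cube satisfies the Baum--Connes conjecture with coefficients, then so does $G$.
\item\label{M3} If the stabilizer of every cube is $K$-amenable, then so is $G$.
\item\label{M4} If the stabilizer of every cube satisfies the strong Baum--Connes conjecture, then so does $G$.
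\item\label{M5} If the stabilizer of every cube has a $\gamma$-element, then so does $G$.
\end{enumerate}
\end{Thm}
\begin{proof}
Fix a vertex $o$ of $X$ and let $d$ be the combinatorial distance.
Let $W$ be the set of half-spaces that contain some, but not all, points of the orbit $Go$.
Two vertices are separated by only finitely many hyperplanes, so $W$ is a countable $G$-set.
Let $m$ be the characteristic function of the set of those half-spaces in $W$ that contain $o$.
Then $gm$ and $m$ differ at exactly $2d(o,go)$ points, and we are in the situation of the Setup.

Suppose a subgroup $L$ fixes $v\in V$, and let $l$ be the number of points at which $v$ and $m$ differ.
Then $d(o,go)\leq l$ for all $g\in L$.
A group that acts on a CAT(0) cube complex with a bounded orbit stabilizes a cube (see \cite{Ge} or \cite{Ro}, Section 11).
So every elliptic subgroup is contained in the stabilizer of a cube of $X$.
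The first claim now follows from Corollary \ref{generate} by induction in stages.

The algebras for which the assembly map is bijective form a localizing subcategory (see \cite{MN}, Section 5).
It contains $\Ind_L^GD$ if and only if the assembly map for $L$ and $D$ is bijective (see \cite{CE}, Section 2).
Thus \eqref{M1} implies \eqref{M2}.

By (K3) the algebras $D$ for which $D\rtimes G\to D\rtimes_rG$ is a $\KK$-equivalence also form a localizing subcategory.
By Green's imprimitivity theorem it contains all algebras induced from $K$-amenable subgroups.
This gives \eqref{M3}.
Claim \eqref{M4} holds because $\Ind_L^G$ maps $\mathcal{P}_L$ to $\mathcal{P}_G$.

For the last claim consider the localizing subcategory of those $G$-algebras $D$ with $\KK^G_\ast(D\otimes\mathsf{N},\mathsf{P})=0$.
Let $L$ be a subgroup with a $\gamma$-element and $D'$ an $L$-algebra.
By (K3) we have
$$\KK^G_\ast((\Ind_L^GD')\otimes\mathsf{N},\mathsf{P})\cong\KK^L_\ast(D'\otimes\mathsf{N},\mathsf{P}).$$
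The right hand side vanishes, since $D'\otimes\mathsf{N}\in\mathcal{N}_L$ and $\mathsf{P}\in\mathcal{P}_L$.
By \eqref{M1} the subcategory contains $\C$, which proves \eqref{M5}.
\end{proof}

\begin{Cor}
Every countable group of birational transformations of a smooth complex projective surface has a $\gamma$-element.
In particular, it satisfies the Novikov conjecture.
\end{Cor}
\begin{proof}
By a theorem of Lonjou and Urech (see \cite{LU}) such a group acts on a CAT(0) cube complex, the blow-up complex, and each vertex stabilizer embeds in the automorphism group of a smooth projective surface.
The kernel of the action of such an automorphism group on the second real cohomology is an algebraic group (see \cite{Li}).
By Chevalley's structure theorem the stabilizer of a cube therefore has a finite subnormal series whose factors are linear or abelian.

Countable linear groups are exact (see \cite{GHW}), and exactness is preserved by extensions (see \cite{KW}).
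Exact groups embed coarsely in Hilbert space and hence have a $\gamma$-element (see \cite{Tu2}).
So Theorem \ref{main} \eqref{M5} applies.
\end{proof}

\subsection{Free abelianized extensions}
Let $F$ be the free group on a countable set $\Sigma$, let $R\subseteq F$ be a normal subgroup, and put $H=F/R$.
We write $\bar g$ for the image of $g\in F$ in $H$.
Let $E=H\times\Sigma$ be the set of oriented edges of the Cayley graph of $H$, and let $b\colon\Z[E]\to\Z[H]$ be the boundary map.

Every $g\in F$ determines a path from $1$ to $\bar g$ and thus a chain $\xi(g)\in\Z[E]$.
We have
$$\xi(gg')=\xi(g)+\bar g\,\xi(g')\qquad\text{and}\qquad b(\xi(g))=\bar g-1.$$
The fundamental group of the Cayley graph is $R$, and its first homology group is the kernel of $b$.
Hence $\xi(g)=0$ if and only if $g\in[R,R]$.
This is the geometric form of the Magnus embedding (see \cite{Ma}).

\begin{Thm}\label{free}
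Let $R_0\subseteq[R,R]$ be a normal subgroup of $F$ such that $[R,R]/R_0$ has the Haagerup property, and put $G=F/R_0$.
\begin{enumerate}[(i)]
\item The group $G$ satisfies the strong Baum--Connes conjecture.
In particular, it is $K$-amenable and satisfies the Baum--Connes conjecture with coefficients.
\item If $[R,R]/R_0$ is torsion-free, then so is $G$, the canonical trace takes integer values on $K_0(C^{\ast}_r(G))$, and $C^{\ast}_r(G)$ has no idempotents other than $0$ and $1$.
\end{enumerate}
Both claims apply to $G=F/[R,R]$.
They also apply if $R_0$ is any later term of the derived series or the lower central series of $R$.
\end{Thm}
\begin{proof}
We let $F$ act on $W=E\times\Z$ by
$$g(e,k)=\bigl(\bar ge,\ k+\xi(g)(\bar ge)\bigr).$$
The subgroup $[R,R]$ acts trivially, so $W$ is a $G$-set.
Let $m$ be the characteristic function of $E\times\Z_{\leq0}$.
Then $gm$ is the characteristic function of $\{(e,k)\mid k\leq\xi(g)(e)\}$, and it differs from $m$ at only finitely many points.

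For $v\in V$ define a chain $y_v\in\Z[E]$ by $y_v(e)=\sum_k\bigl(v(e,k)-m(e,k)\bigr)$.
From $gv-m=g(v-m)+(gm-m)$ we get
$$y_{gv}=\bar g\,y_v+\xi(g).$$
Suppose that $g$ fixes $v$.
Applying $b$, we see that the element $1+b(y_v)\in\Z[H]$ is invariant under left multiplication by $\bar g$.
It has finite support and its coefficients sum to $1$.
So $\bar g$ has finite order, and this order divides $1$.
Hence $\bar g=1$ and $\xi(g)=0$.

Thus every elliptic subgroup of $G$ is contained in $[R,R]/R_0$ and, by \cite{HK}, satisfies the strong Baum--Connes conjecture.
It follows that $\cL\subseteq\mathcal{P}_G$, and Corollary \ref{generate} gives the first claim.

A finite subgroup $L\subseteq G$ fixes the function $\max_{g\in L}gm\in V$, so it is contained in $[R,R]/R_0$.
Under the hypothesis of the second claim $G$ is therefore torsion-free.
For a torsion-free group, surjectivity of the assembly map implies that the canonical trace is integral on $K_0(C^{\ast}_r(G))$, and hence that there are no non-trivial idempotents (see \cite{Va}, Section 6.3).

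Finally, $R$ is a free group.
Its quotients by the terms of its derived and lower central series are solvable and torsion-free, which gives the last assertion.
\end{proof}

\begin{Rem}
If $H$ is infinite and has property (T), then $G=F/[R,R]$ does not have the Haagerup property, so it is not covered by \cite{HK}.
This follows from a standard argument with spectral measures (cf.~\cite{CT}).
Fix a non-zero element $c$ of $M=R/[R,R]\subseteq\Z[E]$.
Its orbit under $H$ is infinite.
Let $\eta$ be a unit vector in a unitary representation of $G$, and let $\mu$ be its spectral measure on the dual group of $M$.
Suppose $\eta$ is nearly fixed by $c$ and by lifts of a Kazhdan set of $H$.
Then the half-density $\mu^{1/2}$ is nearly fixed by the Kazhdan set, hence uniformly by all of $H$.
So the matrix coefficient of $\eta$ is close to $1$ on the whole orbit of $c$ and does not vanish at infinity.
\end{Rem}

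\end{document}
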